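\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{lmodern}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\title{Triangle-factors and powers of cycles in pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $d$-regular graph on $n$ vertices with second eigenvalue $\lambda \le \eps d^2/n$, for small $\eps>0$, can be partitioned into the square of a cycle and $O(\eps^2 n)$ triangles. This strengthens the theorems of Nenadov and Morris on triangle-factors. The triangles cannot be avoided: we construct graphs with $\lambda = O(d^{5/2}/n^{3/2})$ and no square of a Hamilton cycle. This answers a question of Nenadov in the negative and shows that a bound of Allen, B\"ottcher, H\`an, Kohayakawa and Person is optimal. For every $k \ge 2$ we show that $\lambda \le \eps d^{k+1/2}/n^{k-1/2}$ forces the $k$-th power of a Hamilton cycle. This improves the previous bound for all $k \ge 3$ and is optimal for $k = 3$.
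\end{abstract}

\section{Introduction}

The \emph{$k$-th power} of a graph is obtained by joining every two vertices at distance at most $k$. The second power is called the \emph{square}. Any $k+1$ consecutive vertices in the $k$-th power of a cycle form a clique. Thus, if $k+1$ divides $n$, a graph on $n$ vertices with the $k$-th power of a Hamilton cycle has a \emph{$K_{k+1}$-factor}, that is, a partition of its vertices into copies of $K_{k+1}$.

In dense graphs the stronger structure comes at no extra cost. Corr\'adi and Hajnal \cite{CH} (for $k=2$) and Hajnal and Szemer\'edi \cite{HS} showed that minimum degree $kn/(k+1)$ forces a $K_{k+1}$-factor. Koml\'os, S\'ark\"ozy and Szemer\'edi \cite{KoSS} proved that for large $n$ it also forces the $k$-th power of a Hamilton cycle. To what extent does this remain true in sparse pseudorandom graphs?

Let $G$ be a $d$-regular graph with adjacency eigenvalues $\lambda_1 \ge \ldots \ge \lambda_n$. Its \emph{second eigenvalue} is $\lambda = \max\{|\lambda_2|, |\lambda_n|\}$. By the expander mixing lemma, $G$ is $(d/n,\lambda)$-bijumbled, where a graph is \emph{$(p,\beta)$-bijumbled} if all vertex sets $X,Y$ satisfy
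$$
	\bigl| e(X,Y) - p|X||Y| \bigr| \le \beta \sqrt{|X||Y|}.
$$
Here $e(X,Y)$ counts the ordered pairs in $X \times Y$ which are edges. We always assume $d,p>0$.

Krivelevich, Sudakov and Szab\'o \cite{KSS} proved that $\lambda = o(d^3/(n^2 \log n))$ gives a triangle-factor when $3$ divides $n$. Building on a construction of Alon \cite{Alon}, they also found triangle-free graphs with $\lambda = O(d^2/n)$ for every order of magnitude of $d$ between $n^{2/3}$ and $n$. Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP} showed that $\lambda \le \eps d^{5/2}/n^{3/2}$ gives the square of a Hamilton cycle. For triangle-factors, Nenadov \cite{Nen} relaxed the condition to $\lambda \le \eps d^2/(n \log n)$, and Morris \cite{Mor} reached the optimal $\lambda \le \eps d^2/n$. Our first result shows that under this optimal condition almost all the triangles can be taken from the square of a single cycle.

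\begin{theorem} \label{thm:main}
	There exist $\eps, C > 0$ such that every $d$-regular graph on $n$ vertices with second eigenvalue $\lambda \le \eps d^2/n$ can be partitioned into the square of a cycle and at most $C\lambda^2 n^3/d^4$ triangles.
\end{theorem}

If $3$ divides $n$ then it divides the length of the cycle, so Theorem \ref{thm:main} contains the results of \cite{Nen} and \cite{Mor} on triangle-factors. Our proof uses neither of them.

It is natural to hope that no triangles are needed. Indeed, Nenadov \cite{Nen} asked whether $\beta = o(np^2/\log n)$ ensures the square of a Hamilton cycle. We show that this is false, and that the bound of Allen et al.\ is the right one.

\begin{theorem} \label{thm:lower}
	Let $k \in \{2,3\}$. For every $d = d(n)$ with $n^{1-1/(2k)} \le d \le n$ there is a regular graph with $\Theta(n)$ vertices, degree $\Theta(d)$ and second eigenvalue $O(d^{k+1/2}/n^{k-1/2})$ which does not contain the $k$-th power of a Hamilton cycle. Moreover, $\Omega(d^{2k}/n^{2k-1})$ of its vertices lie on no $k$-th power of a cycle which covers more than half of the graph.
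\end{theorem}

For $k=2$ and $d = n^{3/4}$ these graphs have $\lambda = O(\sqrt d)$, so they are optimally pseudorandom. Taking instead $d/n$ to be a small multiple of $\eps^2$ shows that, for every fixed $\eps$, the number of triangles in Theorem \ref{thm:main} may have to be linear in $n$.

We obtain Theorem \ref{thm:main} as a special case of a statement about bijumbled graphs and cliques of any size.

\begin{theorem} \label{thm:bijumbled}
	For every $k \ge 2$ and $\alpha > 0$ there exist $\eps, C > 0$ such that the following holds. Every $(p,\beta)$-bijumbled graph on $n$ vertices with $\beta \le \eps p^k n$ and minimum degree at least $\alpha pn$ can be partitioned into the $k$-th power of a cycle and at most $C\beta^2/(p^{2k}n)$ copies of $K_{k+1}$.
\end{theorem}

This strengthens the theorem of Morris \cite{Mor} on $K_{k+1}$-factors, which has the same hypothesis. The bound on $\beta$ is optimal for $k=2$, and also for $k=3$ by the $K_4$-free graphs of Han, Ihringer and Van Maldeghem \cite{HIV}. Our last result gives conditions under which the cycle is spanning.

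\begin{theorem} \label{thm:hamilton}
	For every $k \ge 2$ and $\alpha>0$ there exists $\eps>0$ such that a $(p,\beta)$-bijumbled graph $G$ on $n$ vertices contains the $k$-th power of a Hamilton cycle in each of the following cases:
	\begin{enumerate}[(i)]
		\item $\beta \le \eps p^{k+1/2} n$ and $G$ has minimum degree at least $\alpha pn$;
		\item $\beta \le \eps p^k n$ and $G$ is vertex-transitive.
	\end{enumerate}
\end{theorem}

Case (i) is due to Allen et al.\ \cite{ABHKP} for $k=2$, while for $k \ge 3$ they require $\beta \le \eps p^{3k/2} n$. By Theorem \ref{thm:lower}, case (i) is optimal up to the value of $\eps$ for $k \in \{2,3\}$. We do not know whether it is optimal for $k \ge 4$. Case (ii) is optimal for $k=2$, since Alon's triangle-free graphs are Cayley graphs.

\section{Preliminaries} \label{sec:prelim}

Until the end of Section \ref{sec:proof}, $k \ge 2$ is fixed and $G$ is a $(p,\beta)$-bijumbled graph on $n$ vertices with $\beta \le \eps p^k n$. The constant $\eps$ is chosen last and is sufficiently small. Implicit constants may depend on the other constants, but not on $\eps$. We write $x = a \pm b$ for $|x - a| \le b$, and we abbreviate $Q \cup \{u\}$ and $Q \setminus \{u\}$ to $Q+u$ and $Q-u$. The common neighbourhood of a set $Q$ is $N(Q)$, with $N(\emptyset) = V(G)$. A \emph{$q$-random} set contains each element independently with probability $q$.

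We use the concentration inequalities of Chernoff, Hoeffding, Bernstein and McDiarmid in their standard forms. In particular, if $\Sigma$ is a sum of independent random variables with values in $[0,b]$, $\mu \ge \E \Sigma$ and $0<\delta \le 1$, then $\Pr[|\Sigma - \E \Sigma| \ge \delta\mu] \le 2e^{-\delta^2\mu/(3b)}$. We also need the following three results.

\begin{theorem}[Haxell \cite{Hax}] \label{thm:hax}
	Let $\cF_1, \ldots, \cF_t$ be families of sets of size at most $\Lambda$. Suppose that for every non-empty $I \subseteq [t]$ and every set $X$ with $|X| \le 2\Lambda|I|$, some member of $\bigcup_{i \in I} \cF_i$ is disjoint from $X$. Then one can choose pairwise disjoint sets $S_i \in \cF_i$, $i \in [t]$.
\end{theorem}

\begin{theorem}[Janson \cite{Jan}] \label{thm:janson}
	Let $\nu$ assign non-negative weights to non-empty subsets of a finite set, and let $Z$ be a $q$-random subset. Put $\mu = \sum_S \nu(S)$ and $\Delta = \sum_{S \cap S' \ne \emptyset} \nu(S)\nu(S') q^{-|S \cap S'|}$, where the sum is over ordered pairs and includes $S = S'$. Then $Z$ contains a set of positive weight with probability at least $1 - e^{-\mu^2/(2\Delta)}$.
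\end{theorem}

The weighted form follows from the usual one by repeating each set $S$ a number of times proportional to $\nu(S)q^{-|S|}$.

\begin{theorem}[Bilu and Linial {\cite[Lemma 3.3]{BL}}] \label{thm:BL}
	Let $0<b \le D$ and let $A$ be a real symmetric matrix whose rows have $\ell_1$-norm at most $D$. If $|\one_X^{\mathsf T} A \one_Y| \le b\sqrt{|X||Y|}$ for all sets $X, Y$, then $\|A\| = O(b(1 + \log(D/b)))$.
\end{theorem}

Next we record some consequences of bijumbledness. The first allows us to assume that $n$ is large.

\begin{lemma} \label{lemma:large}
	We have $n \ge 1/\eps$ and $p^k n \ge n^{1/3}$. If $p \le 1/2$ then $\beta \ge \sqrt{pn}/3$.
\end{lemma}
\begin{proof}
	Taking $X = Y = \{v\}$ gives $p \le \beta \le \eps pn$. This proves the first claim, and also the second if $p > 1/2$. Let $p \le 1/2$. Since $e(V(G),V(G)) \ge pn^2/2$, some vertex $v$ has degree at least $pn/2$. Taking $X = \{v\}$ and $Y = N(v)$ gives $\beta \ge \sqrt{pn}/3$. Hence $p^{2k-1}n \ge 1$, and so $p^k n \ge n^{(k-1)/(2k-1)} \ge n^{1/3}$.
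\end{proof}

\begin{lemma} \label{lemma:degree}
	For every $W \subseteq V(G)$ and $t>0$, all but at most $2\beta^2|W|/t^2$ vertices have $p|W| \pm t$ neighbours in $W$.
\end{lemma}
\begin{proof}
	If $X$ is the set of vertices with too many neighbours in $W$, or the set of those with too few, then $t|X| \le \beta\sqrt{|X||W|}$.
\end{proof}

\begin{lemma} \label{lemma:clique}
	Every set of at least $2^{k-1}\eps pn$ vertices contains a copy of $K_k$.
\end{lemma}
\begin{proof}
	If $|W| \ge 2\beta/p$ then $e(W,W) \ge p|W|^2/2$, so some vertex of $W$ has at least $p|W|/2$ neighbours in $W$. By induction on $j \ge 2$, every set of at least $(2/p)^{j-1}\beta$ vertices contains $K_j$.
\end{proof}

\begin{lemma} \label{lemma:sparsify}
	Let $\alpha, \eta \in (0,1]$ be constants and $\theta = \alpha/2$. If $G$ has minimum degree at least $\alpha pn$, then it has a spanning $(\theta p, O(\beta + \sqrt{pn}))$-bijumbled subgraph $G'$ with all degrees $(1 \pm \eta)\theta pn$.
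\end{lemma}
\begin{proof}
	Let $B$ be the set of vertices whose degree is not $(1 \pm \eta/4)pn$. By Lemma \ref{lemma:degree}, $|B| = O(\beta^2/(p^2 n))$, which is at most $\eta\theta pn/4$. Keep each edge of $G - B$ independently with probability $\theta$. For each $v \in B$ keep $\lfloor \theta pn \rfloor$ edges from $v$ to $V(G) \setminus B$, and delete all other edges. By Chernoff's inequality, with high probability the degrees are as required.

	Write $e'$ for edge counts in $G'$. If $X \subseteq B$ and $Y$ is arbitrary, then $p\sqrt{|X||Y|} \le p\sqrt{|B|n} = O(\beta)$. Thus both $e'(X,Y)$ and $\theta p|X||Y|$ are $O(\beta\sqrt{|X||Y|})$. It now suffices to show that, with high probability, all $X, Y \subseteq V(G) \setminus B$ satisfy
	$$
		|e'(X,Y) - \theta e(X,Y)| \le 2(\beta + \sqrt{pn})\sqrt{|X||Y|}.
	$$
	This is trivial if $e(X,Y) \le 2\beta\sqrt{|X||Y|}$. Otherwise $e(X,Y) \le 2p|X||Y|$ by bijumbledness, and Hoeffding's inequality bounds the probability of failure by $2e^{-2n}$. There are at most $4^n$ pairs $X,Y$.
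\end{proof}

The final lemma of this section packs disjoint copies of a random set. Let $X$ be a random subset of a linearly ordered set $V$ with $|V| \le n$. For $v \in V$, let $h_v(X)$ be the conditional probability of $v \in X$ given $X \cap \{u : u < v\}$.

\begin{lemma} \label{lemma:pack}
	Let $0<\delta<1$, $0<\eta \le \delta^2/(100\log n)$ and $m \in \mathbb{N}$. Suppose that $h_v \le \eta$ and $m\Pr[v \in X] \le 1 - \delta$ for every $v \in V$. Let $\cF$ be a family of at most $n^2$ functions of $X$ with values in $[0,\eta]$. Then there are pairwise disjoint sets $X_1, \ldots, X_m$, each a possible value of $X$, such that every $f \in \cF$ satisfies
	\begin{equation} \label{eq:pack}
		\sum_{j=1}^m f(X_j) = m\E f(X) \pm \delta\max\{1, m\E f(X)\}.
	\end{equation}
\end{lemma}
\begin{proof}
	We build $X_1, \ldots, X_m$ simultaneously, going through $V$ in order. When we reach $v$, the numbers $h_j = h_v(X_j)$ are already determined. If $\sum_j h_j \le 1$, give $v$ to at most one set, choosing $X_j$ with probability $h_j$. Otherwise give $v$ to each $X_j$ independently with probability $h_j$. We claim that every positive function $F$ with $\max F \le 3\min F$ satisfies
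	\begin{equation} \label{eq:moment}
		\E \prod_j F(X_j) \le \bigl(\E F(X)^2\bigr)^{m/2}.
	\end{equation}
	(This is in the spirit of an inequality of Carlen, Lieb and Loss \cite{CLL} for random permutations.)

	Let $F_v(X)$ be the square root of the conditional expectation of $F(X)^2$ given $X \cap \{u : u \le v\}$. It suffices to show that $\prod_j F_v(X_j)$ is a supermartingale. Condition on all steps before $v$. Then $F_v(X_j)$ takes some value $a_j$ if $X_j$ does not receive $v$, and $a_j(1+y_j)$ if it does, where $-1 \le y_j \le 2$. The expectation of the product is $\prod_j a_j$ times either $1 + \sum_j h_jy_j$ or $\prod_j (1 + h_jy_j)$, so it is at most $\prod_j a_j e^{h_jy_j}$. Before this step the $j$-th factor was $a_j(1 + 2h_jy_j + h_jy_j^2)^{1/2}$. As $h_j \le 1/4$ and $e^x \le 1 + x + x^2$ for $x \le 1$, we have $e^{2h_jy_j} \le 1 + 2h_jy_j + h_jy_j^2$. This proves \eqref{eq:moment}.

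	Given $f$ with values in $[0,\eta]$, apply \eqref{eq:moment} to $F = e^{\theta f/\eta}$ with $\theta = \pm\delta/4$. We get
	$$
		\E \exp\Bigl(\theta\sum_j f(X_j)/\eta\Bigr) \le \exp\bigl((\theta + 2\theta^2)\, m\E f(X)/\eta\bigr).
	$$
	By Markov's inequality, \eqref{eq:pack} fails with probability at most $2e^{-\delta^2/(8\eta)} \le 2n^{-12}$. So with positive probability it holds for all $f \in \cF$ and for all the functions $h_v$. As $\E h_v(X) = \Pr[v \in X]$, we then have $\sum_j h_v(X_j) \le 1$ for every $v$, and so the sets are disjoint.
\end{proof}

\section{The main building block: complexes of cliques} \label{sec:complex}

Some cliques of $G$ may have far too few common neighbours, so we work with a subfamily in which this does not happen. Let $\cC$ be a non-empty family of cliques of $G$ of size at most $k+1$ which is closed under taking subsets. For $Q \in \cC$ let $L(Q) = \{u \notin Q : Q + u \in \cC\}$, and let $V(\cC) = L(\emptyset)$. We call $\cC$ a \emph{$\gamma$-complex} if every $Q \in \cC$ of size $j \le k$ satisfies
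\begin{equation} \label{eq:complex}
	|N(Q)| \le (1+\gamma)p^jn \qquad \text{and} \qquad |L(Q)| \ge (1-\gamma)p^jn.
\end{equation}
We write $\cC - A$ for the family of members of $\cC$ which are disjoint from $A$. The following is immediate from the definition.

\begin{observation} \label{obs:complex}
	A union of $\gamma$-complexes is a $\gamma$-complex. If $\cC$ is a $\gamma$-complex and $|A \cap L(Q)| \le \gamma p^{|Q|}n$ for all $Q \in \cC$ with $|Q| \le k$, then $\cC - A$ is a $2\gamma$-complex.
\end{observation}

The next two lemmas provide complexes. They are the source of the exponents $k$ and $k+1/2$. In both of them $\gamma \in (0,1/2)$ is a constant.

\begin{lemma} \label{lemma:core}
	There is a $\gamma$-complex $\cC$ in $G$ with $|V(G) \setminus V(\cC)| = O(\beta^2/(p^{2k}n))$.
\end{lemma}
\begin{proof}
	Let $\xi = \beta^2/(p^kn)^2 \le \eps^2$ and $\gamma_j = (10k)^{j-k}\gamma$. Start with the family $\cC$ of all cliques of size at most $k+1$. Call a current member of size $j \le k$ \emph{healthy} if it satisfies \eqref{eq:complex} with $\gamma_j$ in place of $\gamma$, and \emph{unhealthy} otherwise. While $\emptyset$ is healthy and some member is unhealthy, choose an inclusion-minimal unhealthy member and \emph{discard} it, which means that we delete it together with all its supersets. Let $b_j$ be the number of discarded sets of size $j$, not counting those deleted as supersets. In particular $b_{k+1} = 0$.

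	Fix $1 \le j \le k$. Call a set $P$ of size $j-1$ \emph{sound} if at some moment $P$ and all its subsets are healthy members. Choosing the vertices one by one, we see that there are $O(p^{\binom{j-1}{2}}n^{j-1})$ sound sets. For sound $P$, let $X_P$ be the set $N(P) \setminus L(P)$ at the last moment at which $P$ is a healthy member. Then
	$$
		|N(P)| = (1 \pm \gamma_{j-1})p^{j-1}n \qquad\text{and}\qquad |X_P| \le 2\gamma_{j-1}p^{j-1}n.
	$$
	Call a vertex \emph{irregular for $P$} if, for $W = N(P)$ or $W = X_P$, its number of neighbours in $W$ is not $p|W| \pm \gamma_{j-1}p^jn$. By Lemma \ref{lemma:degree} the number of such vertices is $O(\xi p^{2k-j-1}n)$, which is $O(\xi p^{j-1}n)$ as $j \le k$.

	Consider the moment at which a set $Q$ of size $j$ is discarded. Each $Q - x$ is then healthy and sound. Suppose that no $x \in Q$ is irregular for $Q - x$. Then $|N(Q)| = (1 \pm 2\gamma_{j-1})p^jn$, so $Q$ is unhealthy because $|L(Q)| < (1-\gamma_j)p^jn$. Moreover, for each $x \in Q$ we have
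	$$
		|N(Q) \setminus L(Q-x)| \le |N(x) \cap X_{Q-x}| \le 3\gamma_{j-1}p^jn.
	$$
	Hence there are at least $(\gamma_j - (3k+2)\gamma_{j-1})p^jn \ge \gamma_jp^jn/2$ vertices $u \in N(Q)$ such that $Q+u$ is not in $\cC$ although all its proper subsets are. Each such $Q+u$ must have been discarded itself. It follows that
	$$
		b_j = O\Bigl(\xi p^{\binom{j}{2}}n^j + \frac{b_{j+1}}{p^jn}\Bigr),
	$$
	and downward induction gives $b_j = O(\xi p^{\binom{j}{2}}n^j)$. In particular only $b_1 = O(\xi n) < \gamma_0n$ vertices are lost. Thus $\emptyset$ stays healthy, and the process ends with a $\gamma$-complex.
\end{proof}

\begin{lemma} \label{lemma:spanning}
	Let $\eta = \gamma/(2k)$. If $\beta \le \eps p^{k+1/2}n$ and all degrees in $G$ are $(1 \pm \eta)pn$, then there is a $\gamma$-complex $\cC$ with $V(\cC) = V(G)$.
\end{lemma}
\begin{proof}
	Let $\cC$ consist of the cliques $Q$ of size at most $k+1$ such that every $P \subseteq Q$ of size $i \le k$ has $|N(P)| = (1 \pm i\eta)p^in$. Then $V(\cC) = V(G)$. Let $Q \in \cC$ have size $j \le k$. If $u \in N(Q) \setminus L(Q)$, then for some $P \subseteq Q$ of size $i \le k-1$ the number of neighbours of $u$ in $N(P)$ is not $p|N(P)| \pm \eta p^{i+1}n$. By Lemma \ref{lemma:degree} there are only $O(\beta^2/(p^{k+1}n)) = O(\eps^2p^kn)$ such vertices $u$. This gives \eqref{eq:complex}.
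\end{proof}

We now define a random walk on a $\gamma$-complex $\cC$. A \emph{tuple} is an ordering of a member of $\cC$, and a \emph{state} is a tuple of length $k$. A \emph{walk} is a sequence of vertices in which every $k+1$ consecutive ones form a tuple. It is a \emph{path} if its vertices are distinct. Juxtaposition denotes concatenation.

Let $\pi$ be a probability distribution which is positive on the tuples of length $k+1$, zero elsewhere, and invariant under permutations of coordinates. For shorter tuples $t$ we write $\pi(t)$ for the marginal probability, and we put $\pi(v \mid t) = \pi(tv)/\pi(t)$. This defines a stationary random walk $(x_i)_{i \in \mathbb{Z}}$: every $k+1$ consecutive vertices have law $\pi$, and given the past, $x_{i+1}$ has law $\pi(\,\cdot \mid x_{i-k+1} \ldots x_i)$. By the symmetry of $\pi$, the reversed walk has the same law. Let $K$ be the transition kernel from the state $x_1 \ldots x_k$ to the state $x_{k+1} \ldots x_{2k}$. Its adjoint $K^*$ in $L^2(\pi)$ is the kernel in the opposite direction.

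\begin{lemma} \label{lemma:walk}
	Let $\cC$ be a $\gamma$-complex, where $\gamma$ is sufficiently small in terms of $k$. Then $\pi$ can be chosen so that
	\begin{enumerate}[(a)]
		\item $\pi(t) = (1 \pm 1/2)\,p^{-\binom{j}{2}}n^{-j}$ for every tuple $t$ of length $j$;
		\item $\pi(v) = 1/|V(\cC)|$ for every $v \in V(\cC)$;
		\item $\|Kf\| \le \|f\|/2$ in $L^2(\pi)$ for every function $f$ on states with mean zero.
	\end{enumerate}
\end{lemma}
\begin{proof}
	In this proof implicit constants depend only on $k$. Let $\pi_0$ be the uniform distribution on tuples of length $k+1$. We first show that (a) and (c) hold whenever $\pi = (1 \pm O(\gamma))\pi_0$. Each tuple of length $j \le k$ has $(1 \pm \gamma)p^jn$ extensions, so (a) holds with $O(\gamma)$ in place of $1/2$.

	For (c) we use a local-to-global argument from the theory of high-dimensional expanders (compare \cite{KO}). Let $P$ be a tuple of length $j-1 \le k-1$ and put $D = p^jn$. Let $A_P$ be the adjacency matrix of the graph on $L(P)$ in which $yz$ is an edge if $Pyz$ is a tuple. By \eqref{eq:complex}, this graph is obtained from $G[L(P)]$ by deleting at most $2\gamma D$ edges at each vertex. Let $J$ be the all-ones matrix. Then $A_P - pJ$ satisfies the hypothesis of Theorem \ref{thm:BL} with $b = (\eps + 2\gamma)D$ and row norms at most $4D$. Furthermore,
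	$$
		\frac{\pi(Pyz)}{\sqrt{\pi(Py)\pi(Pz)}} = (1 \pm O(\gamma))\frac{A_P(y,z)}{D}.
	$$
	So for small $\gamma$ and $\eps$, the symmetric matrix on the left is within $\sigma = 1/(2k^2)$ of the rank one matrix $pJ/D$ in operator norm. It is similar to the transition matrix $\pi(z \mid Py)$, whose non-trivial eigenvalues therefore have absolute value at most $\sigma$. Averaging over $P$, for a random tuple $Pyz$ with law $\pi$ and any function $f$ of $(P,z)$ we get
	\begin{equation} \label{eq:local}
		\bigl\| \E[f \mid P,y] - \E[f \mid P] \bigr\| \le \sigma\|f\|.
	\end{equation}

	Let $T$ be the one-step operator on states, so that $K = T^k$ and
	$$
		Tf(x_1 \ldots x_k) = \E[f(x_2 \ldots x_{k+1}) \mid x_1, \ldots, x_k].
	$$
	Suppose that $f$ depends only on the last $j \ge 1$ coordinates. By \eqref{eq:local} we can remove $x_1, \ldots, x_{k-j+1}$ from the conditioning one at a time, at a cost of $\sigma\|f\|$ each. Thus $Tf$ is within $k\sigma\|f\|$ of a function which depends only on the last $j-1$ coordinates, has the same mean as $f$, and has norm at most $\|f\|$. As $T$ is a contraction, $k$ such steps give $\|Kf - \E f\| \le k^2\sigma\|f\|$ for every $f$. This is (c).

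	It remains to achieve (b) by a small change of $\pi_0$. Let $n' = |V(\cC)|$ and $r(u) = \pi_0(u) - 1/n'$, so that $\sum_u r(u) = 0$ and $|r(u)| \le \tau/n'$ for some $\tau = O(\gamma)$. Consider the walk defined by $\pi_0$. Given $x_1, \ldots, x_k$, the vertices $x_0$ and $x_{k+1}$ are independent and identically distributed. In particular $c(u,v) = \Pr[x_0 = u,\, x_{k+1} = v]$ is symmetric. Since $k \ge 2$, these two vertices belong to the consecutive states $x_0 \ldots x_{k-1}$ and $x_k \ldots x_{2k-1}$. So (c) shows that every partition $V(\cC) = X \cup Y$ satisfies
	$$
		\sum_{u \in X,\, v \in Y} c(u,v) \ge \frac{\pi_0(X)\pi_0(Y)}{2} \ge \frac{\min\{|X|,|Y|\}}{6n'} \ge \frac{1}{6\tau}\Bigl|\sum_{u \in X} r(u)\Bigr|.
	$$
	By the max-flow min-cut theorem there is an antisymmetric function $\phi$ with $|\phi| \le 6\tau$ and $\sum_v c(u,v)\phi(u,v) = r(u)$ for all $u$. To each ordering of a set $Q \in \cC$ of size $k+1$ assign the probability
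	$$
		\frac{1}{(k+1)!}\,\E\Bigl[\bigl(1 - (k+1)\phi(x_0,x_{k+1})\bigr)\one_{\{x_0, \ldots, x_k\} = Q}\Bigr].
	$$
	This defines $\pi = (1 \pm O(\gamma))\pi_0$ with $\pi(u) = \pi_0(u) - \sum_{i=0}^k \E[\phi(x_0,x_{k+1})\one_{x_i = u}]$. The term $i=0$ equals $r(u)$, and the other terms vanish by antisymmetry. Hence $\pi(u) = 1/n'$.
\end{proof}

\section{Connecting and covering} \label{sec:connect}

In this section $\cC$ is a $\gamma$-complex and $\pi$ is as in Lemma \ref{lemma:walk}. By part (a) of that lemma and Lemma \ref{lemma:large}, every tuple $t$ of length at most $k$ and every vertex $v$ satisfy
\begin{equation} \label{eq:kappa}
	\pi(v \mid t) \le \kappa := 3n^{-1/3}.
\end{equation}

A \emph{request} is a triple $(s,v,s')$, where $s$ and $s'$ are states and $v$ is either a vertex of $\cC$ or a dummy symbol $*$. A set $S$ with $v \notin S$ is a \emph{connector} for this request if $S$ has an ordering $\sigma$ such that $s\sigma s'$ is a walk and, unless $v = *$, so does $S + v$. A connector can thus be used with or without $v$. The shape of our connectors goes back to K\"uhn and Osthus \cite{KuO} (see also \cite{ABHKP,NS}). What is new here is the way they are found. Let $\Lambda = \log^5 n$.

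\begin{lemma} \label{lemma:connector}
	For each $u \in V(\cC)$ there is a function $g_u$ on states, vertices and $*$, with values in $[0,n^{-1/4}]$ and
	$$
		g_u(*) = 0, \qquad \sum_s \pi(s)g_u(s) \le \frac{\log^6 n}{n}, \qquad \sum_v g_u(v) \le \log^6 n,
	$$
	such that every request $(s,v,s')$ has a random connector $S$ of size at most $\Lambda$ satisfying
	\begin{enumerate}[(i)]
		\item $\Pr[U \subseteq S] \le n^{-|U|/5}$ for every set $U$;
		\item $\Pr[u \in S] \le g_u(s) + g_u(v) + g_u(s')$ for every $u \in V(\cC)$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	Let $\ell = 4\lceil \log^2 n \rceil$. Every state has probability at least $n^{-k}/2$. So by Lemma \ref{lemma:walk}(c), any product $H$ of at least $\ell$ kernels from $\{K,K^*\}$ satisfies
	\begin{equation} \label{eq:mix}
		H(s,s') = (1 \pm 1/4)\pi(s') \quad \text{for all states } s,s'.
	\end{equation}
	A \emph{bridge} from $s$ to $s'$ is a Markov chain $s = s_0, s_1, \ldots, s_{3\ell+1}$, with a prescribed sequence of kernels from $\{K,K^*\}$, conditioned on $s_{3\ell+1} = s'$. It is \emph{straight} if all kernels equal $K$, in which case the concatenation of its states is a walk. Split the $3\ell$ interior states into three \emph{blocks} of $\ell$ consecutive states. Bridges have the following property.
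	\begin{itemize}
		\item[($\star$)] If one block is omitted, the law of the other two is at most twice the law obtained from two independent unconditioned chains, one run forwards from $s$ and one run backwards from $s'$.
	\end{itemize}
	Indeed, if the omitted block lies between $s_i$ and $s_j$, then the ratio of the two laws is $H'(s_i,s_j)/\pi(s_j)$ divided by $H(s,s')/\pi(s')$. Here $H'$ is the product of the kernels between $s_i$ and $s_j$, and $H$ is the product of all of them. By \eqref{eq:mix} the ratio is at most $2$. Note also that in an unconditioned chain we can reveal the vertices one at a time, and by \eqref{eq:kappa} each takes any given value with conditional probability at most $\kappa$.

	If $v = *$, we take a straight bridge from $s$ to $s'$ and list the vertices of its interior states. Otherwise let $h = 3\ell/2$, which is even, and proceed in three stages.
	\begin{enumerate}
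		\item Sample the stationary walk conditioned on $x_0 = v$. Put $a_0 = x_{-k} \ldots x_{-1}$ and $c_h = x_1 \ldots x_k$. Then $a_0vc_h$ is a walk.
		\item Sample a bridge $a_0, c_0, a_1, c_1, \ldots, a_h, c_h$ with kernels $K, K^*, K, \ldots, K$. Then all the $a_ic_i$, and all the $a_{i+1}c_i$ with $i<h$, are walks.
		\item Independently sample straight bridges from $s$ to $a_0$, from $c_i$ to $a_{i+2}$ for $0 \le i \le h-2$, from $c_{h-1}$ to $s'$, and from $c_h$ to $a_1$.
	\end{enumerate}
	List the vertices of all the $a_i$ and $c_i$, and those of the interior states in stage 3. The list has $O(\log^4 n) \le \Lambda$ positions. Writing $\leadsto$ for the bridges of stage 3, we have the two walks
	\begin{align*}
		& s \leadsto a_0c_0 \leadsto a_2c_2 \leadsto \cdots \leadsto a_hc_h \leadsto a_1c_1 \leadsto a_3c_3 \leadsto \cdots \leadsto a_{h-1}c_{h-1} \leadsto s', \\
		& s \leadsto a_0vc_h \leadsto a_1c_0 \leadsto a_2c_1 \leadsto \cdots \leadsto a_hc_{h-1} \leadsto s'.
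	\end{align*}
	Each uses every position once, and the second also uses $v$. Hence the listed vertices form a connector, provided that they are distinct and different from $v$.

	Any two positions in one bridge lie in at most two blocks. Exposing the stages in order and using ($\star$), we see that two given positions carry the same vertex with probability at most $2\kappa$. The same bound holds for a given position to carry $v$. As $\Lambda^2\kappa = o(1)$, we obtain a connector with probability at least $1/2$. Let $S$ be the set of listed vertices conditioned on this event. The conditioning at most doubles probabilities, and the estimates on positions below refer to the list before it.

	Among any $t$ positions in a bridge, at least $2t/3$ lie in some two blocks. Applying ($\star$) to one bridge after another, any $t$ positions of the list carry prescribed vertices with probability at most $(2\kappa^{2/3})^t$. Thus $\Pr[U \subseteq S] \le 2(2\Lambda\kappa^{2/3})^{|U|}$, which gives (i).

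	Finally, consider a single position. Apply ($\star$) at most twice, once in stage 3 and once in stage 2. The law of the vertex in this position is then at most four times the law of a fixed coordinate in an unconditioned chain, with prescribed kernels, started from one of $s$, $s'$, $a_0$ and $c_h$. This last law depends on only one of $s$, $v$ and $s'$, and gives each vertex probability at most $\kappa$. By Lemma \ref{lemma:walk}(b) it becomes uniform on $V(\cC)$ if we average over $s$ or $s'$ with law $\pi$, or over a uniformly random $v$. For a state or vertex $x$, let $g_u(x)$ be eight times the sum of the probabilities of $u$ under all those laws which depend on $x$. Here we include both kinds of requests and, for a state, both roles $s$ and $s'$. Then (ii) holds, $g_u = O(\Lambda\kappa)$, and both averages of $g_u$ are $O(\Lambda/n)$.
\end{proof}

Call a sequence of at most $n$ requests $(s_i,v_i,s_i')$ \emph{$\rho$-light} if $\sum_i (g_u(s_i) + g_u(v_i) + g_u(s_i')) \le \rho$ for every $u \in V(\cC)$. As in \cite{NS}, we combine the theorems of Janson and Haxell to find disjoint connectors.

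\begin{lemma} \label{lemma:link}
	Let $a \in (0,1)$ be a constant and let $Z$ be a $q$-random subset of $V(\cC)$, where $q = n^{-a/20}$. With high probability, every $n^{-a}$-light sequence of requests has pairwise disjoint connectors contained in $Z$.
\end{lemma}
\begin{proof}
	A subsequence of a light sequence is light. So by Theorem \ref{thm:hax} it suffices to show the following with high probability: for every $n^{-a}$-light sequence of $t \ge 1$ requests and every set $X$ with $|X| \le 2\Lambda t$, one of the requests has a connector of size at most $\Lambda$ in $Z \setminus X$.

	Fix such a sequence and such a set $X$, and let $S_1, \ldots, S_t$ be the random connectors from Lemma \ref{lemma:connector}. Put $\nu(S) = \sum_i \Pr[S_i = S]$ if $S \cap X = \emptyset$, and $\nu(S) = 0$ otherwise. By (ii), the total weight $\mu$ satisfies $t \ge \mu \ge t - |X|n^{-a} \ge t/2$. By (i) and (ii), every non-empty set $U$ satisfies
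	$$
		\sum_{S \supseteq U} \nu(S) \le \min\{n^{-a},\, n^{1-|U|/5}\} \le n^{-a|U|/10} = q^{2|U|}.
	$$
	Therefore
	$$
		\Delta \le \sum_S \nu(S) \sum_{\emptyset \ne U \subseteq S} q^{-|U|} \sum_{S' \supseteq U} \nu(S') \le t\bigl((1+q)^\Lambda - 1\bigr) \le 2\Lambda qt.
	$$
	By Theorem \ref{thm:janson} the probability of failure is at most $e^{-t/(16\Lambda q)}$. There are only $n^{O(\Lambda t)}$ choices for the sequence and for $X$, so a union bound finishes the proof.
\end{proof}

The next lemma covers almost all of $\cC$ with long paths, so that the requests needed to join them are light. Let $M = \lfloor n^{1/(50k)} \rfloor$.

\begin{lemma} \label{lemma:cover}
	Let $\mathcal{G}$ be a family of at most $n$ functions on states and vertices, with values in $[0,n^{-1/4}]$, such that every $g \in \mathcal{G}$ has $\sum_s \pi(s)g(s) \le \log^7 n/n$ and $\sum_v g(v) \le \log^7 n$. Then $V(\cC)$ can be partitioned into paths $P_1, \ldots, P_b$ with $M$ vertices each and a set $U$ with $|U| \le b$, such that every $g \in \mathcal{G}$ satisfies
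	$$
		\sum_{i=1}^b \bigl(g(s_i) + g(s_i')\bigr) + \sum_{v \in U} g(v) \le M^{-1/2},
	$$
	where $s_i$ and $s_i'$ are the first and the last state of $P_i$.
\end{lemma}
\begin{proof}
	Let $n' = |V(\cC)|$ and $\delta = n^{-1/20}$, and note that $M \le n^{1/100}$. Put each vertex independently and uniformly into one of the sets $V_1, \ldots, V_M$. By \eqref{eq:kappa} and Chernoff's inequality, with high probability
	\begin{equation} \label{eq:layers}
		\pi(V_i \mid t) = (1 \pm \delta)/M
	\end{equation}
	for all $i$ and all tuples $t$ of length at most $k$. We claim that, with high probability, all $g \in \mathcal{G}$ and $i \in \{0, M-k\}$ also satisfy
	\begin{equation} \label{eq:ends}
		\sum_{s \in V_{i+1} \times \cdots \times V_{i+k}} \pi(s)g(s) \le 2M^{-k}\,\frac{\log^7 n}{n}.
	\end{equation}
	The expectation of the left side is at most half of the right side. Moving a vertex $v$ changes the sum by at most $c_v = \sum_{s \ni v} \pi(s)g(s) = O(n^{-5/4})$. As $\sum_v c_v \le k\log^7 n/n$, we get $\sum_v c_v^2 = O(n^{-9/4}\log^7 n)$. Since $M^k \le n^{1/50}$, the claim follows from McDiarmid's inequality. Fix a partition satisfying \eqref{eq:layers} and \eqref{eq:ends}.

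	Define a random path $x_1x_2\ldots$ as follows. Having chosen $x_1, \ldots, x_{i-1}$, where $i \le M$, let $t$ be the tuple of the last $\min\{k,i-1\}$ of them. Choose $x_i = v \in V_i$ with probability $(1-2\delta)M\pi(v \mid t)$, and stop with the remaining probability. By \eqref{eq:layers}, the latter is between $\delta$ and $3\delta$. Let $X$ be the set of chosen vertices, and call it \emph{complete} if $|X| = M$.

	For $j = \min\{k,i\}$ and a tuple $t \in V_{i-j+1} \times \cdots \times V_i$, we claim that
	\begin{equation} \label{eq:law}
		(1-3\delta)^i M^j\pi(t) \le \Pr[x_{i-j+1} \ldots x_i = t] \le M^j\pi(t).
	\end{equation}
	For $i \le k$ the probability is exactly $(1-2\delta)^iM^i\pi(t)$. For $i>k$, apply induction and sum over the value $y \in V_{i-k}$ of $x_{i-k}$. By the symmetry of $\pi$ and \eqref{eq:layers},
	$$
		(1-2\delta)M^{k+1}\sum_{y \in V_{i-k}} \pi(yt) = (1-2\delta)(1 \pm \delta)M^k\pi(t),
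	$$
	which gives \eqref{eq:law}. Now sum \eqref{eq:law} over all coordinates of $t$ but the last, one at a time, using \eqref{eq:layers} for each. As $\pi(v) = 1/n'$, every vertex $v$ satisfies
	\begin{equation} \label{eq:marginal}
		(1 - O(M\delta))\frac{M}{n'} \le \Pr[v \in X \text{ and } X \text{ is complete}] \le \Pr[v \in X] \le (1+\delta)^k\frac{M}{n'}.
	\end{equation}

	Order $V(\cC)$ so that $V_1 < \cdots < V_M$. We apply Lemma \ref{lemma:pack} with $\eta = n^{-1/5}$ and $m = \lfloor (1-2k\delta)n'/M \rfloor$. Since the stopping probability is always at least $\delta$, we have $h_v \le M\kappa/\delta \le \eta$. By \eqref{eq:marginal}, $m\Pr[v \in X] \le 1-\delta$. For each $g \in \mathcal{G}$, and also for the constant function $g = 1/n$, we put two functions into $\cF$. Both vanish if $X$ is not complete. Otherwise the first is $\sum_{v \in X} g(v)$, and the second is the sum of $g$ over the first and the last state. Their values are at most $Mn^{-1/4} \le \eta$.

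	Let $P_1, \ldots, P_b$ be the complete paths among the resulting $X_1, \ldots, X_m$, and let $U$ be the set of vertices not on them. By \eqref{eq:pack} and \eqref{eq:marginal}, $\sum_{v \in U} g(v) = O(M\delta\log^7 n) = o(1/M)$. For $g = 1/n$ this says that $|U| = o(n/M)$, and hence $|U| \le b$. By \eqref{eq:pack}, \eqref{eq:ends} and \eqref{eq:law}, $\sum_i (g(s_i) + g(s_i')) \le 4\log^7 n/M + \delta$. The lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:bijumbled} and \ref{thm:hamilton}} \label{sec:proof}

Both theorems are deduced from the following statement.

\begin{theorem} \label{thm:complex}
	There is $\gamma = \gamma(k) > 0$ such that, for every $\gamma$-complex $\cC$ in $G$, the graph $G[V(\cC)]$ contains the $k$-th power of a Hamilton cycle.
\end{theorem}

We use the absorbing method. First we set aside a small random set $R$ and build a path from which any subset of $R$ can be removed. Then we cover almost everything else with long paths. Finally we use $R$ to join all the paths and to pick up the uncovered vertices. This scheme, including the use of conditioned random walks and random layers, follows the work of Brada\v{c} and Janzer \cite{BJ} on Hamilton cycles in regular expanders, which builds on \cite{CJMM}. In our setting the walk moves on cliques rather than on vertices, and the near-regularity needed for the covering step is restored by a second application of Lemma \ref{lemma:walk}.

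\begin{proof}[Proof of Theorem \ref{thm:complex}]
	Choose $\gamma$ so that Lemma \ref{lemma:walk} applies to $2\gamma$-complexes. Let $\pi$ and $g_u$ be given by Lemmas \ref{lemma:walk} and \ref{lemma:connector} for $\cC$, and let $a = 1/(200k)$. Independently put each vertex of $\cC$ into $R$ with probability $n^{-a/20}$, into $Z$ with probability $n^{-a/800}$, and otherwise into neither set. By Lemma \ref{lemma:link} and Chernoff's inequality, we can fix $R$ and $Z$ such that
	\begin{itemize}
		\item every $n^{-a}$-light sequence of requests has disjoint connectors in $R$;
		\item every $n^{-a/40}$-light sequence of requests has disjoint connectors in $Z$;
		\item $|R| \le 2n^{1-a/20}$, and $\sum_{v \in R} g_u(v) \le n^{-a/30}$ for every $u$;
		\item $|(R \cup Z) \cap L(Q)| = o(p^{|Q|}n)$ for every $Q \in \cC$ with $|Q| \le k$.
	\end{itemize}
	Write $R = \{v_1, \ldots, v_r\}$.

	Sample $\lceil 3n^{1-a/20} \rceil$ independent states with law $\pi$. By Chernoff's inequality, with high probability the sum of each $g_u$ over these states is at most $n^{-a/30}$, and they contain $o(p^{|Q|}n)$ vertices of each $L(Q)$. A given sample meets $R \cup Z$ or another sample with probability $o(1)$. So by Markov's inequality we can fix an outcome with these properties in which some $r+1$ samples $t_0, \ldots, t_r$ are pairwise disjoint and avoid $R \cup Z$.

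	The requests $(t_{i-1},v_i,t_i)$, $i \in [r]$, form an $n^{-a/40}$-light sequence, so they have disjoint connectors in $Z$. Let $A$ be the union of these connectors, the states $t_i$, and $R$. Each connector can be traversed with or without its vertex $v_i$. Hence
	\begin{equation} \label{eq:absorb}
		\text{for every $R' \subseteq R$ there is a path from $t_0$ to $t_r$ with vertex set $A \setminus R'$.}
	\end{equation}

	By Observation \ref{obs:complex}, $\cC' = \cC - A$ is a $2\gamma$-complex. Let $\pi'$ be given by Lemma \ref{lemma:walk} for $\cC'$. By part (a) of that lemma, $\pi' \le 3\pi$. We can therefore apply Lemma \ref{lemma:cover} to $\cC'$, $\pi'$ and the restrictions of the functions $g_u$. This partitions $V(\cC) \setminus A$ into paths $P_1, \ldots, P_b$, with first states $s_i$ and last states $s_i'$, and a set $U$ with $|U| \le b$.

	Put $s_0' = t_r$ and $s_{b+1} = t_0$. Let $w_0, \ldots, w_b$ be the vertices of $U$, each listed once, followed by copies of $*$. The requests $(s_i',w_i,s_{i+1})$, $0 \le i \le b$, form an $n^{-a}$-light sequence, because $M^{-1/2} + 2n^{-1/4} \le n^{-a}$. So they have disjoint connectors in $R$. We traverse each connector together with $w_i$ whenever $w_i \ne *$. This joins $P_1, \ldots, P_b$ into a path from $t_r$ to $t_0$, whose interior consists of $V(\cC) \setminus A$ and a set $R' \subseteq R$. Together with the path from \eqref{eq:absorb}, it gives a cyclic ordering of $V(\cC)$ in which every $k+1$ consecutive vertices form a clique.
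\end{proof}

In the next two proofs $\gamma$ is the constant from Theorem \ref{thm:complex}, and we assume that $\alpha \le 1$.

\begin{proof}[Proof of Theorem \ref{thm:bijumbled}]
	By Lemma \ref{lemma:core} there is a $(\gamma/2)$-complex $\cC$ such that $B = V(G) \setminus V(\cC)$ has size $O(\beta^2/(p^{2k}n)) = O(\eps^2n)$. Let $c = \alpha\gamma/100$. By considering a $(\gamma/8)$-random set, we find $Y \subseteq V(G)$ such that $|Y| \ge 10cn$, every vertex has at least $10cpn$ neighbours in $Y$, and $|Y \cap L(Q)| \le \gamma p^{|Q|}n/2$ for all $Q \in \cC$ with $|Q| \le k$. We will cover $B$ with at most $|B|$ disjoint copies of $K_{k+1}$ inside $B \cup Y$. If $A$ is their union, then $\cC - A$ is a $\gamma$-complex on $V(G) \setminus A$ by Observation \ref{obs:complex}, and Theorem \ref{thm:complex} finishes the proof.

	By Lemma \ref{lemma:clique}, every set of $cpn$ vertices contains $K_k$. Let $B_1$ be the set of vertices of $B$ with fewer than $4cpn$ neighbours in $Y \setminus B$. As $|Y \setminus B| \ge 8cn$, Lemma \ref{lemma:degree} gives $|B_1| = O(\eps^2p^2n)$, so $(k+1)|B_1| \le cpn$. We can thus cover $B_1$ greedily: as long as some $v \in B_1$ is uncovered, extend it by a copy of $K_k$ among its unused neighbours in $Y$.

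	Let $B_2$ and $Y'$ be the sets of unused vertices in $B$ and in $Y \setminus B$. Each $v \in B_2$ has at least $3cpn$ neighbours in $Y'$. Let $\cF_v$ be the family of $k$-cliques in $N(v) \cap Y'$. If $\emptyset \ne I \subseteq B_2$ and $|X| \le 2k|I|$, then
	$$
		e(I,X) \le \bigl(2kp|B| + \sqrt{2k}\,\beta\bigr)|I| \le cpn|I|.
	$$
	So some $v \in I$ has at least $2cpn$ neighbours in $Y' \setminus X$, and a member of $\cF_v$ avoids $X$. By Theorem \ref{thm:hax} we can cover $B_2$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hamilton}]
	By Theorem \ref{thm:complex} it suffices to find a $\gamma$-complex on $V(G)$, in $G$ or in a suitably bijumbled spanning subgraph.

	(i) Apply Lemma \ref{lemma:sparsify} with $\eta = \gamma/(2k)$, and put $p' = \alpha p/2$. By Lemma \ref{lemma:large} we have $\sqrt{pn} \le 3\beta$ if $p \le 1/2$, and $\sqrt{pn} = O(\sqrt{\eps}\,p^{k+1/2}n)$ if $p > 1/2$. So the subgraph $G'$ is $(p', O(\sqrt{\eps}\,(p')^{k+1/2}n))$-bijumbled and has all degrees $(1 \pm \eta)p'n$. Lemma \ref{lemma:spanning} gives the required complex in $G'$.

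	(ii) By Lemma \ref{lemma:core} and Observation \ref{obs:complex}, the union of all $\gamma$-complexes in $G$ is a $\gamma$-complex. Its vertex set is non-empty and invariant under automorphisms, so it equals $V(G)$.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}} \label{sec:lower}

We construct a graph with a small set $S$ in which no $k$-clique has a common neighbour outside $S$. A power of a cycle which contains $k$ consecutive vertices of $S$ can never leave $S$. We then force this to happen by adding one vertex whose neighbours all lie in $S$. The set $S$ is large enough for this vertex to have the correct degree.

Let $k \in \{2,3\}$ and $m = 2k-1$, and let $q$ be a large prime. On $\F_q^m$ consider the non-degenerate quadratic form
$$
	\Phi(z) = z_0^2 + z_1z_2 + \cdots + z_{m-2}z_{m-1},
$$
and let $\Sigma_t = \{z : \Phi(z) = t\}$. For a set $X \subseteq \F_q^m$ write $\widehat{X}(\xi) = \sum_{z \in X} \omega^{\xi \cdot z}$, where $\omega = e^{2\pi i/q}$. For $a \ne 0$ the Gauss sum $\sum_z \omega^{a\Phi(z) + \xi \cdot z}$ has modulus $q^{m/2}$. By Fourier inversion and Parseval's identity in the variable $t$,
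\begin{equation} \label{eq:gauss}
	|\Sigma_t| = q^{m-1} \pm q^{m/2} \qquad \text{and} \qquad \sum_{t \in \F_q} |\widehat{\Sigma}_t(\xi)|^2 \le q^m \quad \text{for } \xi \ne 0.
\end{equation}

The next lemma supplies the connection sets. The use of a sum-free set to destroy triangles on lines is an idea of Kopparty; see also Conlon \cite{Con}.

\begin{lemma} \label{lemma:sets}
	There are a set $D = -D \subseteq \Sigma_0 \setminus \{0\}$ of size $(1/3 + o(1))q^{m-1}$ and, for each non-square $t$, a set $D_t \subseteq \Sigma_t$ of size $|D|$, such that
	\begin{enumerate}[(i)]
		\item no three collinear points of $\F_q^m$ have all their differences in $D$;
		\item $|\widehat{D}(\xi)|^2 + \sum_t |\widehat{D}_t(\xi)|^2 = O(q^m)$ for every $\xi \ne 0$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	The set $I \subseteq \F_q$ of integers between $q/3$ and $2q/3$ is symmetric and sum-free. The cone $\Sigma_0$ is a union of $O(q^{m-2})$ lines through the origin. On each of them independently choose a uniformly random non-zero vector $u$, and put $\{au : a \in I\}$ into $D$. Then $D$ has the stated size and (i) holds.

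	Fix $\xi \ne 0$. We have $\E\widehat{D}(\xi) = \frac{|I|}{q-1}(\widehat{\Sigma}_0(\xi) - 1) = O(q^{m/2})$. The contribution of a line to $\widehat{D}(\xi)$ is constant if $\xi \cdot u = 0$. Otherwise it is $\sum_{a \in I} \omega^{ab}$ for a uniformly random $b \ne 0$, which has modulus at most $q$ and, by Parseval's identity, second moment at most $q$. So the variance of $\widehat{D}(\xi)$ is $O(q^{m-1})$. By Bernstein's inequality and $m \ge 3$, a deviation of $q^{m/2}$ has probability $e^{-\Omega(\sqrt{q})}$. We can therefore fix $D$ with $\widehat{D}(\xi) = O(q^{m/2})$ for all $\xi \ne 0$.

	Independently for each non-square $t$, let $D_t$ be a uniformly random subset of $\Sigma_t$ of size $|D|$. Again fix $\xi \ne 0$. We have $|\E\widehat{D}_t(\xi)| \le |\widehat{\Sigma}_t(\xi)|$. By Hoeffding's inequality for sampling without replacement, $Y_t = |\widehat{D}_t(\xi) - \E\widehat{D}_t(\xi)|^2/|D|$ satisfies $\Pr[Y_t > y] \le 4e^{-y/4}$, and hence $\E e^{Y_t/8} \le 5$. Thus $\sum_t Y_t \le 24q$, except with probability at most $5^qe^{-3q}$. Now (ii) follows from \eqref{eq:gauss} and a union bound over $\xi$.
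\end{proof}

We also use the theorem of Tikhomirov and Youssef \cite{TY} that, for fixed $\theta>0$ and $N^\theta \le r \le N/2$, a random $r$-regular graph on $N$ vertices has second eigenvalue $O(\sqrt{r})$ with high probability.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
	Let $S = \F_q^m$ and $W = \F_q^m \times \{t \in \F_q : t \text{ is a non-square}\}$. Put $r = |D|(q-1)/2$ and $d_0 = |D| + r = (1/6 + o(1))q^m$. Both are even, since $|D|$ is. Define a graph $H$ on $S \cup W$ as follows:
	\begin{itemize}
		\item join $x,y \in S$ if $x - y \in D$;
		\item join $x \in S$ to $(z,t) \in W$ if $z - x \in D_t$;
		\item on $W$ place any $r$-regular graph with second eigenvalue $O(\sqrt{r})$.
	\end{itemize}

	Every vertex has $|D|$ neighbours in $S$ and $r$ neighbours in $W$. So $H$ is $d_0$-regular, and the functions which are constant on $S$ and on $W$ form an invariant subspace with eigenvalues $d_0$ and $0$. Its orthogonal complement consists of the functions with sum zero on both $S$ and $W$. On such functions the three kinds of edges give operators of norm at most
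	$$
		\max_{\xi \ne 0} |\widehat{D}(\xi)|, \qquad \max_{\xi \ne 0} \Bigl(\sum_t |\widehat{D}_t(\xi)|^2\Bigr)^{1/2} \qquad \text{and} \qquad O(\sqrt{r}),
	$$
	respectively. By Lemma \ref{lemma:sets}(ii), $H$ has second eigenvalue $O(q^{m/2})$.

	We claim that no clique $\{x_1, \ldots, x_k\} \subseteq S$ has a common neighbour $(z,t) \in W$. Since $k \le 3$, Lemma \ref{lemma:sets}(i) shows that the differences $x_i - x_1$ span a subspace $U$ of dimension $k-1$. As $\Phi(x_i - x_j) = 0$ for all $i,j$, the form $\Phi$ vanishes on $U$. If $\Phi(z - x_i) = t$ for all $i$, then $z - x_1$ is orthogonal to $U$ with respect to $\Phi$. By Witt's theorem, an isometry maps $U$ to the span of the coordinate vectors $e_1, e_3, \ldots, e_{m-2}$. The orthogonal complement of that span is $\{y : y_2 = y_4 = \cdots = y_{m-1} = 0\}$, on which $\Phi(y) = y_0^2$. Hence $t = \Phi(z - x_1)$ is a square, a contradiction.

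	The graph $H[S]$ is regular of positive degree, so a maximal matching in it covers at least $|S|/2 \ge d_0$ vertices. Delete a matching of $d_0/2$ edges from $H[S]$ and join a new vertex $v$ to its $d_0$ endpoints. The resulting graph $H'$ is $d_0$-regular and has $\Theta(q^{2k})$ vertices. The adjacency matrix has changed by at most $\sqrt{d_0} + 1$ in norm, so $H'$ has second eigenvalue $O(q^{k-1/2})$. Every $k$-clique in $S + v$ has all its common neighbours in $S + v$. In the $k$-th power of a cycle through $v$, the vertex $v$ and the next $k-1$ vertices form such a clique. By induction, the whole cycle lies in $S + v$.

	Finally, given $n$ and $d$, choose a sufficiently large prime $q = \Theta(n/d)$ and let $b = \lceil n/q^{2k} \rceil$. Since $d \ge n^{1-1/(2k)}$, we have $b = \Theta(n/q^{2k}) = \Theta(d^{2k}/n^{2k-1})$. Replace each vertex of $H'$ by an independent set of size $b$, and each edge by a complete bipartite graph. This multiplies the order, the degree and the non-zero eigenvalues by $b$. We obtain a regular graph with $\Theta(n)$ vertices, degree $\Theta(d)$ and second eigenvalue $O(nq^{-k-1/2}) = O(d^{k+1/2}/n^{k-1/2})$. As before, the $k$-th power of a cycle through any of the $b$ copies of $v$ stays among the copies of $S + v$. These form less than half of the graph.
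\end{proof}

\section{Concluding remarks}

\begin{itemize}
	\item It remains open whether the exponent $k + 1/2$ is optimal for $k \ge 4$. In Section \ref{sec:lower} the assumption $k \le 3$ is used only to make the $k$-cliques in $S$ affinely independent. Achieving this for larger $k$ appears to be related to the construction of dense optimally pseudorandom clique-free graphs, which is known only for $K_3$ and $K_4$ \cite{Alon,HIV}.

	\item For $k \in \{2,3\}$ and $\beta = \eps p^kn$, the largest number of cliques needed in Theorem \ref{thm:bijumbled} lies between $\Omega(\eps^{4k}n)$ and $O(\eps^2n)$ for large $n$. We have not determined the correct power of $\eps$. The lower bound comes from graphs whose density depends only on $\eps$, and it would be interesting to know whether linearly many cliques can be necessary when $p \to 0$.

	\item The obstruction in Theorem \ref{thm:lower} is caused by cliques with atypical common neighbourhoods, and some such cliques are necessary. Indeed, suppose that $\beta \le \eps p^kn$ and that every clique of size $j \le k$ has $(1 \pm \gamma)p^jn$ common neighbours. Then the cliques of size at most $k+1$ form a $\gamma$-complex, and Theorem \ref{thm:complex} gives the $k$-th power of a Hamilton cycle.
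\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{ABHKP} P.~Allen, J.~B\"ottcher, H.~H\`an, Y.~Kohayakawa and Y.~Person. Powers of Hamilton cycles in pseudorandom graphs. \emph{Combinatorica}, 37:573--616, 2017.

\bibitem{Alon} N.~Alon. Explicit Ramsey graphs and orthonormal labelings. \emph{Electron. J. Combin.}, 1:R12, 1994.

\bibitem{BL} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 26:495--519, 2006.

\bibitem{BJ} D.~Brada\v{c} and O.~Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043, 2026.

\bibitem{CLL} E.~Carlen, E.~H. Lieb and M.~Loss. An inequality of Hadamard type for permanents. \emph{Methods Appl. Anal.}, 13:1--17, 2006.

\bibitem{CJMM} D.~Chakraborti, O.~Janzer, A.~Methuku and R.~Montgomery. Edge-disjoint cycles with the same vertex set. \emph{Adv. Math.}, 2025.

\bibitem{Con} D.~Conlon. A sequence of triangle-free pseudorandom graphs. \emph{Combin. Probab. Comput.}, 26:195--200, 2017.

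\bibitem{CH} K.~Corr\'adi and A.~Hajnal. On the maximal number of independent circuits in a graph. \emph{Acta Math. Acad. Sci. Hungar.}, 14:423--439, 1963.

\bibitem{HS} A.~Hajnal and E.~Szemer\'edi. Proof of a conjecture of P.~Erd\H{o}s. In \emph{Combinatorial Theory and its Applications II}, pages 601--623. North-Holland, 1970.

\bibitem{HIV} J.~Han, F.~Ihringer and H.~Van Maldeghem. Optimally pseudorandom $K_4$-free graphs. arXiv:2609.32461, 2026.

\bibitem{Hax} P.~E. Haxell. A condition for matchability in hypergraphs. \emph{Graphs Combin.}, 11:245--248, 1995.

\bibitem{Jan} S.~Janson. Poisson approximation for large deviations. \emph{Random Structures Algorithms}, 1:221--229, 1990.

\bibitem{KO} T.~Kaufman and I.~Oppenheim. High order random walks: beyond spectral gap. \emph{Combinatorica}, 40:245--281, 2020.

\bibitem{KoSS} J.~Koml\'os, G.~N. S\'ark\"ozy and E.~Szemer\'edi. Proof of the Seymour conjecture for large graphs. \emph{Ann. Comb.}, 2:43--60, 1998.

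\bibitem{KSS} M.~Krivelevich, B.~Sudakov and T.~Szab\'o. Triangle factors in sparse pseudo-random graphs. \emph{Combinatorica}, 24:403--426, 2004.

\bibitem{KuO} D.~K\"uhn and D.~Osthus. On P\'osa's conjecture for random graphs. \emph{SIAM J. Discrete Math.}, 26:1440--1457, 2012.

\bibitem{Mor} P.~Morris. Clique factors in pseudorandom graphs. \emph{J. Eur. Math. Soc.}, 2025. arXiv:2101.05092.

\bibitem{Nen} R.~Nenadov. Triangle-factors in pseudorandom graphs. \emph{Bull. Lond. Math. Soc.}, 51:421--430, 2019.

\bibitem{NS} R.~Nenadov and N.~\v{S}kori\'c. Powers of Hamilton cycles in random graphs and tight Hamilton cycles in random hypergraphs. \emph{Random Structures Algorithms}, 54:187--208, 2019.

\bibitem{TY} K.~Tikhomirov and P.~Youssef. The spectral gap of dense random regular graphs. \emph{Ann. Probab.}, 47:362--419, 2019.

\end{thebibliography}

\end{document}
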